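\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\db}{\bar\partial}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Hom}{\operatorname{Hom}}
\def\1{\sqrt{-1}\,}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
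\newtheorem{remark}[theorem]{Remark}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1:}\ }%
{\hfill$\blacksquare$\par\medskip}

\begin{document}

\begin{center}
{\LARGE\bf Exact locally conformally K\"ahler manifolds\\[3mm]
admit an automorphic potential}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip

{\small
\hspace{0.1\linewidth}
\begin{minipage}[t]{0.75\linewidth}
{\bf Abstract}\\
Let $M$ be a compact locally conformally K\"ahler (LCK) manifold.
Ornea and Verbitsky showed that $M$ has an LCK metric with potential
if it carries a holomorphic conformal flow which rescales the K\"ahler
form of the covering. We prove that the flow need not be holomorphic.
Equivalently, if the LCK form is exact in Morse--Novikov cohomology,
then $M$ has an LCK metric with positive automorphic potential and
the same Lee class. There is no restriction on the dimension or on
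the monodromy. In particular, an LCK manifold which is homotopy
equivalent to a Hopf manifold has an LCK metric with potential.
\end{minipage}
}

\tableofcontents

\section{Introduction}

\subsection{Conformal flows and LCK manifolds with potential}

A Hermitian form $\omega$ on a connected complex manifold $M$ of
dimension $n\geq2$ is {\bf locally conformally K\"ahler} (LCK) if
$d\omega=\theta\wedge\omega$ for a closed 1-form $\theta$, the
{\bf Lee form}. Throughout the paper $M$ is compact and the
{\bf Lee class} $[\theta]\in H^1(M,\R)$ is non-zero.

Let $\tilde M$ be the smallest covering on which $\theta=-d\tau$ for
a function $\tau$. The form $\Omega=e^\tau\omega$ is K\"ahler. The
deck group $\Gamma$, called the {\bf monodromy group}, satisfies
$\gamma^*\Omega=\chi(\gamma)\Omega$ for an injective character
$\chi:\Gamma\to\R^{>0}$. Thus $\Gamma\cong\Z^b$ with $b\geq1$.

\begin{definition}
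Let $\sigma:\Gamma\to\C^*$ be a character. A form $v$ on $\tilde M$
is {\bf $\sigma$-automorphic} if $\gamma^*v=\sigma(\gamma)v$ for all
$\gamma\in\Gamma$. When $\sigma=\chi$ we simply say {\bf automorphic}.
An {\bf automorphic potential} is a smooth, automorphic, strictly
plurisubharmonic function $\phi$ on $\tilde M$.
\end{definition}

Given such a function, $e^{-\tau}dd^c\phi$ is an LCK form on $M$ with
Lee form $\theta$, called an {\bf LCK metric with potential}. For
$n\geq 3$, the manifolds carrying such metrics are exactly the
submanifolds of linear Hopf manifolds (\cite{OV1}, \cite{OV2}).
Ornea and Verbitsky obtained the following existence criterion.

\begin{theorem}\label{old}
(\cite{OV4}) If a compact LCK manifold has a holomorphic conformal
flow whose lift to $\tilde M$ does not preserve $\Omega$, then it has
an LCK metric with potential.
\end{theorem}

The proof reduces to the case of a holomorphic circle action, treated
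in \cite{OV3}; see Istrati \cite{Is} for the construction of a positive
potential in that case. These arguments average along the flow, so
they need the flow to preserve the complex structure. We show that
this hypothesis can be dropped: a smooth flow which preserves the
conformal class of the 2-form $\omega$ is enough
(Theorem \ref{equivalence}).

\subsection{Exact LCK manifolds}

The cohomology $H^*_\theta(M)$ of $d_\theta=d-\theta\wedge\cdot$ is
the {\bf Morse--Novikov cohomology}. It is the cohomology of the
complex of automorphic forms on $\tilde M$.

\begin{definition}
An LCK form $\omega$ is {\bf exact} if $\omega=d_\theta\eta$ for a
real 1-form $\eta$ on $M$. Equivalently, $\Omega=d\alpha$ for the
automorphic form $\alpha=e^\tau\eta$.
\end{definition}

A metric with potential is exact. Conversely, an exact LCK form has a
potential if the flat line bundle associated with $\chi$ has no first
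holomorphic cohomology (\cite{OV1}). The converse in general would follow
from a twisted $dd^c$-lemma, but Goto \cite{Go} showed that this lemma
fails; see also \cite{OVV}. This left the question of whether an exact
LCK manifold carries \emph{some} metric with potential. It is observed
in \cite[Section 18.4]{OV7} that all known examples do. Our main result
answers the question.

\begin{theorem}\label{main}
Let $(M,\omega,\theta)$ be a compact LCK manifold with $\omega$ exact.
Then $\tilde M$ has a positive automorphic potential. Hence $M$ has an
LCK metric with positive potential and with Lee form $\theta$.
\end{theorem}

\begin{remark}
By Goto's example, one cannot avoid changing the metric. Exactness
cannot be omitted, as Inoue surfaces show (\cite{Ot2}). Besides
Theorem \ref{old}, Theorem \ref{main} contains the result of \cite{OV5}
that a potential of arbitrary sign can be replaced by a positive one.
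It also gives purely topological criteria for the existence of a
potential (Corollaries \ref{circle} and \ref{homotopy}).
\end{remark}

Two recent preprints are related to Theorem \ref{main}, and neither is
used here. Pan, Sheng and You \cite{PSY} prove that the weight bundle
of every compact LCK manifold is pseudoeffective. This gives an
automorphic plurisubharmonic function, which may have zeros and need
not be strictly plurisubharmonic. For $n=2$, the existence of a metric
with potential can also be deduced from the classification of surfaces
together with the global spherical shell theorem of \cite{OAI}.

\subsection{The method of proof}

The form $\alpha$ defines a positive line bundle $E$ on $\tilde M$.
In Sections \ref{flat} and \ref{sections} we show that $E$ has many
holomorphic sections tending to zero as $\tau\to-\infty$. This uses
Taubes' Fourier--Laplace method \cite{Ta}, which is also applied to the
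Dolbeault complex in \cite{OAI}. When $b>1$, dimensions are counted with
a trace in the manner of Atiyah \cite{At} and Connes \cite{Co}.

If there is no potential, the Hahn--Banach theorem produces a positive
current $G$, as in \cite{HL} and \cite{Ot1}. In Section \ref{currents}
we choose a norm on sections which is balanced with respect to $G$, a
variant of Donaldson's $\nu$-balanced norms \cite{Do}. It depends on a
large parameter $N$ and gives a positive $(1,1)$-form $T$. On a fixed
strip, the balancing forces
\[
\Big(\int T\wedge G\Big)\Big(\int T^{n-1}\wedge\omega\Big)\geq N/C,
\]
while exactness makes this product $o(N)$. The product inequality is
modelled on those of Chiose \cite{Ch} and Popovici \cite{Po}. They
solve a Monge--Amp\`ere equation; using sections instead allows $G$ to
be singular.

\section{Flat line bundles on exact LCK manifolds}\label{flat}

\subsection{The Gauduchon metric}

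In Sections \ref{flat}--\ref{currents} the form $\omega$ is exact. We
normalize $d^c$ by $dd^c=\1\partial\db$, and $C$ denotes positive
constants which may change from line to line. Write $\ell=\log\chi$, so
that $\tau\circ\gamma=\tau+\ell(\gamma)$. Note that
\begin{equation}\label{bounded}
|d\tau\wedge\alpha|_\Omega=|\theta\wedge\eta|_\omega\leq C.
\end{equation}

After a conformal change, which does not affect $\Omega$ or $\alpha$,
we may assume that $dd^c\omega^{n-1}=0$ (\cite{Ga}). Put
$\Delta=\tr_\omega dd^c$. The words ``harmonic'' and ``subharmonic''
will refer to $\Delta$. Since
$\omega^{n-1}=e^{(1-n)\tau}\Omega^{n-1}$, the function $e^{(1-n)\tau}$
is harmonic. Therefore
\begin{equation}\label{laplace}
\Delta\tau=(n-1)|\partial\tau|^2,\qquad
\Delta e^{a\tau}=a(a+n-1)|\partial\tau|^2e^{a\tau}.
\end{equation}
The image of $\Delta$ on $C^\infty(M)$ consists of the functions of
mean zero. Hence there is $u_0\in C^\infty(M)$ for which
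$\Delta(\tau+u_0)$ is a positive constant, and then
\begin{equation}\label{barrier}
\Delta e^{\tau+u_0}\geq e^\tau/C.
\end{equation}

\subsection{A vanishing theorem}

Let $\T=\Hom(\Gamma,\C^*)$ and
$\T_a=\{\sigma\in\T:\ |\sigma|=\chi^a\}$. Denote by $L_\sigma$ the flat
holomorphic line bundle on $M$ whose sections are the
$\sigma$-automorphic functions.

\begin{proposition}\label{vanishing}
Assume that $n\geq3$, or that $n=2$ and $b=1$. Then there is $a>1-n$
such that the Dolbeault group $H^1(M,L_\sigma)$ vanishes for all
$\sigma\in\T_a$.
\end{proposition}

\begin{pf}
Choose functions $\tau_\sigma$ with
$\tau_\sigma\circ\gamma=\tau_\sigma+\log|\sigma(\gamma)|$, depending
linearly on $\log|\sigma|$ and equal to $a\tau$ for $\sigma\in\T_a$.
Put $a_0=1-n/2$. Call $\sigma$ \emph{good} if
\begin{itemize}
\item[(a)] $\Delta$ is bijective on $\sigma$-automorphic functions, and
\item[(b)] every $\sigma$-automorphic $(0,1)$-form $v$ with $\db v=0$
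and $\tr_\omega\partial v=0$ is closed.
\end{itemize}

{\bf Step 1.} \emph{If $n\geq3$, all characters in a neighbourhood
$\cU$ of $\T_{a_0}$ are good. If $n=2$, all non-trivial characters in
$\T_0$ are good.}

Condition (a) is open and $\Delta$ has index zero, so it suffices to
check injectivity for $\sigma\in\T_{a_0}$. Let $\Delta u=0$, and let
$m$ be the maximum of $|u|e^{-a_0\tau}$, which is a function on $M$.
By \eqref{laplace}, $|u|-me^{a_0\tau}$ is subharmonic. It attains its
maximum $0$, so it vanishes. If $n\geq3$, then $e^{a_0\tau}$ is not
subharmonic, and $m=0$. If $n=2$, then $u$ is harmonic with constant
modulus. Hence it is constant, and it is zero because $\sigma\neq1$.

In (b), $dv$ is a primitive $(1,1)$-form. Thus
$dv\wedge d\bar v\wedge\Omega^{n-2}$ is a fixed non-zero multiple of
$|dv|^2_\Omega\,\Omega^n$. For $n=2$ and unitary $\sigma$, its integral
over $M$ vanishes by Stokes' formula. For $n\geq3$ we use the primitive
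of $\Omega$, as in \cite{Gr}. Put
$\kappa=e^{-2(\tau_\sigma-a_0\tau)}$. The form
$\kappa\,dv\wedge d\bar v\wedge\Omega^{n-3}\wedge\alpha$ descends to
$M$, so
\[
\int_M\kappa\,dv\wedge d\bar v\wedge\Omega^{n-3}\wedge
(\Omega+d\log\kappa\wedge\alpha)=0.
\]
For $\sigma$ near $\T_{a_0}$, the norm
$|d\log\kappa\wedge\alpha|_\Omega=|d\log\kappa\wedge\eta|_\omega$ is
uniformly small. Hence $dv=0$.

{\bf Step 2.} Let $\cA\subset\T$ be the set of $\sigma$ for which there
is a non-zero closed $\sigma$-automorphic form of type $(1,0)$ or
$(0,1)$. On forms of either type the twisted differential has injective
symbol and depends holomorphically on $\sigma$. So $\cA$ is analytic.
Let $\cV\subset\T$ be the set where the first de Rham cohomology of
$\sigma$-automorphic forms is non-zero. It is computed by a finite
cellular complex, so $\cV$ is algebraic. For good $\sigma$,
\begin{equation}\label{jump}
H^1(M,L_\sigma)\neq0\ \Longrightarrow\ \sigma\in\cA,
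\qquad\quad \sigma\in\cA\ \Longleftrightarrow\ \sigma\in\cV.
\end{equation}
Indeed, by (a) each Dolbeault or de Rham class has a representative $v$
with $\tr_\omega\partial v^{0,1}=0$. By (b), $v^{0,1}$ is closed, and in
the de Rham case so is $v^{1,0}$. Conversely, if $du$ has pure type,
then $\Delta u=0$, and $u=0$ by (a).

The function $\deg\sigma=\int_M\Delta\tau_\sigma\,\omega^n$ is
pluriharmonic on $\T$. By \eqref{laplace}, on $\T_a$ it equals $a$ times
a positive constant. It is bounded below on $\cA$. To see this, let
$v\neq0$ be a holomorphic or antiholomorphic $\sigma$-automorphic
1-form. Then $\Delta\log|v|_\omega\geq-C$, with $C$ depending only on
$\omega$. The function $\log|v|_\omega-\tau_\sigma$ descends to $M$, so
its Laplacian has integral zero. This gives the bound.

{\bf Step 3.} Let $n\geq3$, and let $\cV'$ be an irreducible component
of $\cV$ meeting $\cU$. By \eqref{jump} and analyticity,
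$\cV'\subset\cA$. A pluriharmonic function which is bounded below on
an irreducible algebraic variety is constant. So $\cV'$ meets at most
one torus $\T_a$. There are finitely many components, hence we can
choose $a>1-n$ close to $a_0$ with $\T_a\subset\cU\setminus\cV$. Now
apply \eqref{jump}.

Let $n=2$ and $\T=\C^*$. The set $\{\sigma:H^1(M,L_\sigma)\neq0\}$ is
analytic. If it were all of $\C^*$, then \eqref{jump} would give
$\cA=\C^*$, contrary to the bound on $\deg$. So it is discrete, and it
misses $\T_a$ for some $a>-1$.
\end{pf}

Until Subsection \ref{endproof} we assume that $n\geq3$ or $b=1$, and
we fix such an $a$.

\section{Holomorphic sections on the K\"ahler covering}\label{sections}

\subsection{Integration and traces}

If $b>1$, the function $\tau$ is not proper. We remedy this by
considering all its translates at once. Let $\Lambda$ be the closure of
$\ell(\Gamma)$ in $\R$. Give it the counting measure if $b=1$ and the
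Lebesgue measure if $b>1$. Put
\[
\cM=(\tilde M\times\Lambda)/\Gamma,\qquad
\gamma(x,s)=(\gamma x,s+\ell(\gamma)).
\]
Each $\tilde M\times\{s\}$ injects into $\cM$, and we call it a
{\bf leaf}. The function $\tau-s$ and the leafwise forms $e^{-s}\Omega$,
$e^{-s}\alpha$ descend to $\cM$. We denote them again by
$\tau,\Omega,\alpha$. Then $\tau:\cM\to\R$ is proper. For $b=1$ we have
$\cM=\tilde M$, and the integrals and traces below are the usual ones.
For $b>1$ we have $\cM\cong M\times\R$.

All derivatives are taken along leaves. A function, form, current,
measure or operator on $\cM$ means a measurable $\Gamma$-invariant
family of such objects on the leaves. The constructions below preserve
measurability, and constants never depend on the leaf.

Fix $g\in C_c^\infty(\tilde M)$ with $g\geq0$ and
$\sum_\gamma g\circ\gamma=1$. For a measure $m=(m_s)$ put
$\int_\cM m=\int_\Lambda ds\int g\,dm_s$. Write
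$\Vol(U)=\int_U\Omega^n$ for $U\subset\cM$. The strips
$S_j=\{j\leq\tau<j+1\}$ satisfy $\int_{S_j}\omega^n\leq C$. In
particular, $\Vol\{\tau\leq R\}<\infty$ for every $R$.

Inserting $\sum_\gamma g\circ\gamma=1$ and changing variables by
$\gamma$ gives three standard rules (compare \cite{At}, \cite{Co}).

\smallskip\noindent{\bf Stokes' formula.} Let $Q$ be a current of finite
mass on each strip, and let $D$ be $d$ or $dd^c$. Let $u$ be leafwise
smooth and supported in finitely many strips, with $u$, $du$, $Du$
bounded; if $D=dd^c$, let $u$ be a function. Then
\[
\int_\cM Du\wedge Q=\int_\Lambda\langle Q_s,D(gu_s)\rangle\,ds .
\]
In particular, $\int_\cM du\wedge Q=0$ if $Q$ is closed.

\smallskip\noindent{\bf Fubini's formula.} For a function
$k(x,y)\geq0$ of two points of the same leaf,
\[
\int_\cM dm(x)\int_{\rm leaf}k(x,y)\,dm'(y)=
\int_\cM dm'(y)\int_{\rm leaf}k(x,y)\,dm(x).
\]

\smallskip\noindent{\bf The trace identity.} A positive operator $P$ on
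leafwise $L^2$ spaces defines the measure $W\mapsto\tr(1_WP1_W)$ on each
leaf. Let $\Tr P$ be its integral over $\cM$. Then
$\Tr A^*A=\Tr AA^*$ for any bounded operator $A$ between two such
$L^2$ spaces.

\subsection{Sections which vanish at the small end}

Let $E$ be the trivial Hermitian line bundle with connection
$d-\1\alpha$. Since $d\alpha=\Omega$ has type $(1,1)$, the operator
$\db_E=\db-\1\alpha^{0,1}$ is a holomorphic structure with curvature
form $\Omega$. A holomorphic section $f\not\equiv0$ satisfies
$dd^c\log|f|^2\geq-\Omega$.

We define $L^2$ norms on leaves using
\[
\begin{array}{ll}
\text{the metric $\omega$ and the measure $e^{-2a\tau}\omega^n$}
&\text{on }\{\tau\leq-1\},\\
\text{the metric $\Omega$ and the measure $\Omega^n$}
&\text{on }\{\tau\geq0\},
\end{array}
\]
interpolated by positive functions of $\tau$. The resulting metric is
complete. By the mean value inequality, a holomorphic section
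satisfies $|f|\leq Ce^{a\tau}\|f\|$ on $\{\tau\leq0\}$ and
$|f|\leq C\|f\|$ on $\{\tau\geq0\}$.

On each leaf, let $\cH$ be the space of $L^2$ holomorphic sections of
$E$ which tend to zero uniformly as $\tau\to-\infty$. Its
{\bf Bergman function} is
\[
B_0(x)=\sup\{|f(x)|^2:\ f\in\cH,\ \|f\|\leq1\}.
\]

\begin{lemma}\label{decay}
In the space of all $L^2$ holomorphic sections, $\cH$ is closed of
codimension at most one if $b=1$, and is the whole space if $b>1$. The
function $B_0$ is bounded on $\cM$ and tends to zero uniformly as
$\tau\to-\infty$.
\end{lemma}

\begin{pf}
Let $f$ be an $L^2$ holomorphic section on a leaf, viewed as a function
on $\tilde M$. For a finite set
$\Sigma\subset\{\gamma:|\ell(\gamma)|\leq1\}$ put
$u=(\sum_{\gamma\in\Sigma}|f\circ\gamma|^2)^{1/2}$. Then
$dd^c\log u\geq-C\Omega$. By \eqref{barrier}, $ue^q$ is subharmonic,
where $q$ is a fixed multiple of $e^{\tau+u_0}$.

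Since $f\in L^2$, the function $u$ tends to zero at infinity in each
strip of the leaf. Also $u=O(e^{a\tau})$ as $\tau\to-\infty$, and
$a>1-n$. So the maximum principle applies to
$ue^q-\epsilon e^{(1-n)\tau}$ on $\{\tau\leq j\}$. Letting
$\epsilon\to0$ gives the first of the inequalities
\begin{equation}\label{maximum}
\sup_{\tau\leq j}u\leq C\sup_{\tau=j}u\quad(j\leq0),
\qquad\quad \sup_{\tau=0}u\leq C\|f\|.
\end{equation}
The second follows from the mean value inequality on disjoint small
balls around the points $\gamma x$. The constants do not depend on
$\Sigma$. Taking $\Sigma=\{1\}$, we see that $B_0$ is bounded and $\cH$
is closed.

Recall that a bounded holomorphic function $h$ on $\tilde M$ is
constant (\cite{Li}). Indeed, for $\gamma\in\Gamma$, a suitable limit
$h'$ of translates of $h$ has the property that $|h'\circ\gamma-h'|$
attains a maximum equal to $\sup|h\circ\gamma-h|$. So
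$h'\circ\gamma-h'$ is constant, and it is zero because $h'$ is bounded.
Thus $h$ descends to $M$.

Now let $\|f_i\|\leq1$ and $\tau(x_i)\to-\infty$, on possibly different
leaves. Choose $\gamma_i$ with $\gamma_i^{-1}x_i$ in a fixed compact
subset of $\tilde M$. The functions $f_i\circ\gamma_i$ are uniformly
bounded, and $\db(f_i\circ\gamma_i)\to0$ locally uniformly. Hence a
subsequence converges locally uniformly to a constant $z$. By
\eqref{maximum}, $\#\Sigma\cdot|z|^2\leq C$. If $b>1$, then $\Sigma$ can
be arbitrarily large, so $z=0$. This proves the lemma for $b>1$.

If $b=1$, take $x_i=\gamma^ix_0$ with $\ell(\gamma)<0$. A subsequence of
the functionals $f\mapsto f(x_i)$ converges weakly. If $f$ is in the
kernel of the limit, then along this subsequence $f$ tends to zero
uniformly on the compact sets $\{\tau=\tau(x_i)\}$. By \eqref{maximum},
$f\in\cH$. Finally, \eqref{maximum} and Montel's theorem show that the
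unit ball of $\cH$ is precompact for uniform convergence on
$\{\tau\leq0\}$. So the decay is uniform on this ball.
\end{pf}

\subsection{A lower bound for Bergman functions}

Let $\nu$ be a measure on $\cM$ such that
$\int_{\rm leaf}|f|^2d\nu\leq C_\nu\|f\|^2$ for $f\in\cH$. Denote by
$B_\nu\leq B_0$ the Bergman function of $\cH$ for the norm
\[
\|f\|_\nu^2=\|f\|^2+\int_{\rm leaf}|f|^2d\nu .
\]

\begin{proposition}\label{bergman}
There are constants $c,C>0$, independent of $\nu$, such that
\[
\Vol\{B_\nu<2c\}\leq C\Big(1+\int_\cM B_\nu\,d\nu\Big).
\]
\end{proposition}

\begin{pf}
{\bf Step 1.} We claim that, for some $R$, all compactly supported
$E$-valued $(0,1)$-forms on a leaf satisfy
\begin{equation}\label{basic}
\|v\|^2\leq C\big(\|\db_Ev\|^2+\|\db_E^*v\|^2+\|1_Kv\|^2\big),
\qquad K=\{|\tau|\leq R\}.
\end{equation}
For $\sigma\in\T_a$, give $L_\sigma$ the metric $e^{-2a\tau}|\cdot|^2$.
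By Proposition \ref{vanishing}, Hodge theory and compactness of $\T_a$,
the $L_\sigma$-valued $(0,1)$-forms on $M$ satisfy
$\|v\|^2\leq C(\|\db v\|^2+\|\db^*v\|^2)$, uniformly in $\sigma$. Given
a compactly supported $v$ on $\tilde M$, apply this to
$\sum_\gamma\sigma(\gamma)^{-1}\gamma^*v$ and integrate over $\T_a$.
Plancherel's formula gives the same inequality on $\tilde M$, for the
metric $\omega$ and the measure $e^{-2a\tau}\omega^n$. As
$|\alpha|_\omega=O(e^\tau)$, it persists for $\db_E$ if $v$ is supported
where $\tau\ll0$.

The Ricci form of $\Omega$ is $\Gamma$-invariant, so its $\Omega$-norm
is $O(e^{-\tau})$. The Bochner--Kodaira formula therefore gives the
same inequality if $v$ is supported where $\tau\gg0$. A partition of
unity in $\tau$ now yields \eqref{basic}. By completeness,
\eqref{basic} holds on the common domain of $\db_E$ and $\db_E^*$.

{\bf Step 2.} Let $\Box_p$ be the $\db_E$-Laplacian on $(0,p)$-forms.
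Let $P_1$ be the spectral projection of $\Box_1$ for $[0,\epsilon]$, and
$P_0$ that of $\Box_0$ for $(0,\epsilon]$. For a small fixed
$\epsilon>0$, \eqref{basic} gives $P_1\leq CP_11_KP_1$. Hence
\[
\Tr P_1\leq C\Tr(1_KP_11_K)<\infty,
\]
because interior elliptic estimates bound the kernel of $P_1$ on $K$.
The partial isometry in the polar decomposition of $\db_E$ embeds the
range of $P_0$ into that of $P_1$. So $\Tr P_0\leq\Tr P_1$.

Define $J$ on $\cH$ by $\langle Jf,f\rangle=\int|f|^2d\nu$. Let $\cH'$
be its spectral subspace for $[0,1]$. The trace identity, applied to
$(1+J)^{-1/2}$ followed by restriction to $L^2(\nu)$, gives
\[
\Tr\big(J(1+J)^{-1}\big)=\int_\cM B_\nu\,d\nu .
\]
The projection onto $\cH\ominus\cH'$ is at most $2J(1+J)^{-1}$. Let
$\Pi$ be the sum of $P_0$ and the projection onto
$\ker\Box_0\ominus\cH'$. With Lemma \ref{decay}, we obtain
\begin{equation}\label{trace}
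\Tr\Pi\leq C+2\int_\cM B_\nu\,d\nu .
\end{equation}

{\bf Step 3.} Write $O(x,r)$ for the $\Omega$-ball in the leaf of $x$.
On an $\omega$-ball of fixed radius around $x$, the form
$e^{-\tau(x)}\Omega$ is uniformly positive and has uniformly bounded
derivatives. So it has a potential $h$ on a smaller fixed ball, with
$h(x)=0$ and $h\geq\operatorname{dist}_\omega(x,\cdot)^2/C$. There $E$
has a holomorphic frame of squared length $\exp(-e^{\tau(x)}h)$.
Cutting it off, we obtain, for $r\geq2$ and $\tau(x)\geq R(r)$, a
section $e_x$ supported in $O(x,r)$ and holomorphic on $O(x,1)$, with
\[
|e_x(x)|=1,\qquad\|e_x\|\leq C_0,\qquad\|\db_Ee_x\|\leq C_0/r.
\]
Here $C_0$ does not depend on $r$. The orthogonal projection $f$ of
$e_x$ to $\cH'$ satisfies
\[
\|f\|_\nu^2\leq2C_0^2,\qquad
\|f-e_x\|^2\leq\|\Pi e_x\|^2+\frac{C_0^2}{\epsilon r^2}.
\]
By the mean value inequality there is $\epsilon_0>0$ such that
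$\|f-e_x\|^2\leq2\epsilon_0$ implies $|f(x)|\geq1/2$. Fix $r$ with
$C_0^2/(\epsilon r^2)\leq\epsilon_0$, and put $2c=1/(8C_0^2)$. If
$\tau(x)\geq R(r)$ and $B_\nu(x)<2c$, it follows that
\[
\epsilon_0<\|\Pi e_x\|^2\leq
C_0^2\tr\big(1_{O(x,r)}\Pi1_{O(x,r)}\big).
\]
For $\tau$ large, balls of radius $r$ have bounded volume. Integrating
in $x$ and using Fubini's formula, we get
$\Vol\{\tau\geq R',\,B_\nu<2c\}\leq C\Tr\Pi$ for a fixed $R'$. Since
$\Vol\{\tau\leq R'\}$ is finite, \eqref{trace} completes the proof.
\end{pf}

\section{Positive currents and automorphic potential}\label{currents}

Using \eqref{bounded}, fix $\delta\in(0,1)$ so small that the closed
form $\beta=d(e^{-\delta\tau}\alpha)$ satisfies
\begin{equation}\label{beta}
\tfrac12e^{-\delta\tau}\Omega\leq\beta^{1,1}\leq2e^{-\delta\tau}\Omega .
\end{equation}
Then fix $t\in(\frac12,1)$ with
\begin{equation}\label{exponent}
3(1-t)<\delta/n .
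\end{equation}

\begin{proposition}\label{weight}
There is a smooth, positive, $\chi^t$-automorphic, strictly
plurisubharmonic function on $\tilde M$.
\end{proposition}

We assume that this is false, and reach a contradiction in Subsection
\ref{product}.

\subsection{The obstructing current}

By our assumption, the linear space of pairs
$\big(u,e^{-t\tau}dd^c(e^{t\tau}u)\big)$, $u\in C^\infty(M,\R)$, misses
the open convex cone of pairs consisting of a positive function and a
positive $(1,1)$-form on $M$. The Hahn--Banach theorem gives a measure
$m_0\geq0$ and a positive current $G_0$ of bidimension $(1,1)$, not both
zero, with
\[
\int_Mu\,dm_0+\langle G_0,e^{-t\tau}dd^c(e^{t\tau}u)\rangle=0
\qquad\text{for all }u .
\]
Clearly $G_0\neq0$. Pull $G_0$ back to the leaves and put
$G=e^{-t\tau}G_0$. Taking $u=\sum_\gamma(e^{-t\tau}v)\circ\gamma$, we
obtain on each leaf
\begin{equation}\label{superharmonic}
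\langle G,dd^cv\rangle\leq0\qquad
\text{for all smooth $v\geq0$ with compact support.}
\end{equation}
Also $\int_{S_j}\omega\wedge G\leq Ce^{-tj}$. We need a version of the
Chern--Levine--Nirenberg inequality for $G$.

\begin{lemma}\label{cln}
Let $W$ be an open subset of a coordinate unit ball in a leaf. Let
$h\geq0$ and $u$ be smooth plurisubharmonic functions on $W$, with
$0\leq u\leq A$, $A>0$. Let $0<r_1<r_2$. Suppose that there is a finite
subset $Z$ of the closed ball, disjoint from $W$, such that
$\{h\leq r\}\cup Z$ is compact for all $r<r_2$. Then
\[
\int_{\{h<r_1\}}dd^cu\wedge G\leq
\frac{3A}{r_2-r_1}\int_{\{h<r_2\}}dd^ch\wedge G .
\]
\end{lemma}

\begin{pf}
Put
\[
H=\frac{3A}{r_2-r_1}\Big(h-\frac{r_1+r_2}2\Big),\qquad
u_\epsilon=u+\epsilon\sum_{p\in Z}\log\frac{|z-p|}2 .
\]
Let $w$ be a regularized maximum of $u_\epsilon$ and $H$, equal to their
maximum where they differ by at least $A/4$. The function $w-H\geq0$
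vanishes near $Z$ and where $H\geq5A/4$. So it has compact support in
$\{h<r_2\}$, and \eqref{superharmonic} gives
$\int dd^cw\wedge G\leq\int dd^cH\wedge G$ over that set. Now
$dd^cw\geq0$. On a given compact subset of $\{h<r_1\}$ we have
$w=u_\epsilon$ for small $\epsilon$, and hence $dd^cw\geq dd^cu$.
\end{pf}

Taking $h=|z|^2$ and $u=\log(1+|z|^2/r^2)$, we find for small $r$ that
\begin{equation}\label{small}
(\omega\wedge G_0)(\text{an $\omega$-ball of radius }r)
\leq Cr^2\log(1/r).
\end{equation}
In particular, $\omega\wedge G$ has no atoms.

Choose $R_0>0$ such that $S=\{0\leq\tau\leq R_0\}\subset\cM$ projects
onto $M$. Put $S'=\{-1\leq\tau\leq R_0+1\}$ and
$\mu=1_S\,\omega\wedge G$. Rescale $G$ so that $\int_\cM\mu=1$. By the
mean value inequality, $\int|f|^2d\mu\leq C\|f\|^2$ on $\cH$.

\subsection{Balanced Bergman functions}

Let $N\geq2$. From now on, constants denoted by $C$ or $C_1$ do not
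depend on $N$. Define inductively
\[
\nu_0=0,\qquad\nu_{i+1}=\frac{N\mu}{B_{\nu_i}+2^{-i}} .
\]
The measures $\nu_i$ increase, so the functions $B_{\nu_i}$ decrease to
a limit $B\leq B_0$. Moreover $B_{\nu_i}\nu_i\leq N\mu$. Proposition
\ref{bergman} gives
\begin{equation}\label{volume}
\Vol\{B<2c\}\leq CN .
\end{equation}

On each leaf, $B$ is the Bergman function of the Hilbert space of those
$f\in\cH$ for which the norm $\sup_i\|f\|_{\nu_i}$ is finite. One
inequality is obvious. For the other, take a weak limit of sections
which are extremal for $B_{\nu_i}(x)$.

Let $F=(f_1,f_2,\dots)$ be an orthonormal basis of this space, viewed
as a holomorphic section of $E\otimes l^2$. Then $B=|F|^2$. Put
$Z=\{B=0\}$, an analytic subset of each leaf. For a unit vector
$e\in l^2$, the section $\langle F,e\rangle$ has norm at most one.
Monotone convergence gives the {\bf balancing inequality}
\begin{equation}\label{balanced}
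\int_{{\rm leaf}\setminus Z}\frac{|\langle F,e\rangle|^2}{|F|^2}\,d\mu
\leq\frac1N .
\end{equation}
Outside $Z$, the form $\Theta=\Omega+dd^c\log B\geq0$ is the pullback of
the Fubini--Study form by the map $[F]$ to $\mathbb P(l^2)$. Since
$B\leq B_0\leq C$, Cauchy's estimates give
\begin{equation}\label{cauchy}
|dB|_\Omega+|dd^cB|_\Omega\leq C
\qquad\text{on }\{\tau\geq-R\},\text{ for each fixed }R .
\end{equation}

We now make $\log B$ constant outside a set of finite volume. Choose
two smooth non-decreasing functions, independent of $N$:
\begin{itemize}
\item $\zeta(\tau)>0$ equals $1$ for $\tau\geq R_0+2$, and for
$\tau\leq R_0+1$ it is a constant so small that $\zeta B_0<c/2$;
\item $\lambda:(0,\infty)\to\R$ equals $\log$ on $(0,c/2]$ and is
constant on $[c,\infty)$.
\end{itemize}
Put $\psi=\lambda(\zeta B)$ and $U=\{\zeta B<c\}$. Then $S'\subset U$
and $\Vol(U)\leq CN$. Use $\Theta\geq0$ where $\zeta B\leq c/2$, and
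\eqref{cauchy} elsewhere. We find $C_1\geq2$ such that, outside $Z$,
\begin{equation}\label{T}
T:=C_1\Omega+dd^c\psi\geq\Omega,
\qquad\text{and}\qquad T\geq\Omega+\Theta\ \text{ on }S' .
\end{equation}
Integrals involving $T$ are always taken outside $Z$.

\subsection{Mass estimates}

\begin{lemma}\label{mass}
The set $Z$ is discrete in almost every leaf, and
\[
\int_{S'}T^n\leq CN,\qquad
\int_{S'}T^{n-1}\wedge\omega\leq CN^{1-\delta/n},\qquad
\int_{S'}T\wedge G\leq CN^{3(1-t)} .
\]
\end{lemma}

\begin{pf}
Let $\varrho$ be a smooth convex function with $\varrho(y)=0$ for
$y\leq-1$ and $\varrho(y)=y$ for $y\geq1$. Put
\[
u_k=\varrho(\psi+k)\geq0,\qquad T_k=C_1\Omega+dd^cu_k\geq\Omega .
\]
The function $u_k$ is bounded and leafwise smooth. By Lemma \ref{decay},
it vanishes for $\tau\ll0$. The forms $du_k$ and $dd^cu_k$ vanish outside
$U$, and have bounded $\Omega$-norm by \eqref{cauchy}. These bounds may
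depend on $k$. At each point outside $Z$ we have $T_k=T$ for large $k$.
By Fatou's lemma, it suffices to prove the three estimates for $T_k$,
uniformly in $k$.

Below, $\kappa_j=\kappa(\tau-j)$, where $\kappa\geq0$ is a smooth
function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

{\bf Step 1: the first two estimates.} For $0\leq p\leq n$ we have
\begin{equation}\label{stokes}
\int_UT_k^p\wedge\Omega^{n-p}=C_1^p\Vol(U),\qquad
\int_UT_k^{n-1}\wedge\beta=C_1^{n-1}\int_U\Omega^{n-1}\wedge\beta .
\end{equation}
Indeed, in each case the difference of the integrands is $dv$, where
$v$ and $dv$ are bounded, vanish outside $U$, and vanish for
$\tau\ll0$. Apply Stokes' formula to $\kappa_jv$ and let $j\to\infty$,
using $\Vol(U)<\infty$.

The case $p=n$ gives the first estimate. By \eqref{beta} and
\eqref{stokes},
\[
\int_{S'}T_k^{n-1}\wedge\omega\leq C\int_Ue^{-\delta\tau}\Omega^n
\leq Ce^{(n-\delta)R}+CNe^{-\delta R}
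\]
for every $R$. Taking $e^{nR}=N$ gives the second estimate.

{\bf Step 2: the third estimate.} For all $j$,
\[
\int_{S_j}\Omega\wedge G\leq Ce^{(1-t)j}.
\]
For $j$ above a fixed constant there is a second bound. By
\eqref{cauchy}, the $\Omega$-balls of a fixed small radius centred in
$U\cap S_j$ lie in $\{B<2c\}$, and their volume is at least $1/C$. A
ball of this radius meeting $S_j$ has $\omega$-radius $O(e^{-j/2})$. By
\eqref{small}, its $\Omega\wedge G$-measure is at most $Cje^{-tj}$.
Fubini's formula and \eqref{volume} give
\[
\int_{U\cap S_j}\Omega\wedge G\leq CNje^{-tj}.
\]
Use the first bound for $j\leq3\log N+C$ and the second for the other
$j$. Since $\frac12<t<1$, we get
\[
\int_U\Omega\wedge G\leq CN^{3(1-t)}.
\]

By \eqref{superharmonic}, $\int_\cM dd^c(\kappa_ju_k)\wedge G\leq0$. For
fixed $k$, the terms containing derivatives of $\kappa_j$ are
\[
O\Big(\int_{U\cap S_j}\Omega\wedge G+\int_{S_j}\omega\wedge G\Big),
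\]
and they tend to zero as $j\to\infty$. Hence
$\int_UT_k\wedge G\leq C_1\int_U\Omega\wedge G$, as required.

{\bf Step 3: the set $Z$.} Fix $p\geq1$. Let $Y$ be the union of the
$p$-dimensional irreducible components of $Z$ in all leaves. We claim
that
\begin{equation}\label{finite}
\int_\cM[Y]\wedge\Omega^p\leq
\liminf_k\int_UT_k^{n-p}\wedge\Omega^p<\infty .
\end{equation}
Finiteness follows from \eqref{stokes}. For $p=n$ the first inequality
holds because $Y\subset U$.

Let $p<n$, and let $y\in Y$ be a smooth point of $Z$. Choose a
holomorphic retraction $\pi$ of a small neighbourhood of $y$ onto $Y$,
with $d\pi_y$ the orthogonal projection. We may assume that
$\Omega\geq2^{-1/p}\pi^*(\Omega|_Y)$ there. On each fibre of $\pi$, the
function $\psi$ has an isolated pole, with $\psi\leq\log|z|^2+O(1)$.
Near the boundary of any small ball around the pole, $u_k-k=\psi$ for
large $k$. By Stokes' formula and the comparison theorem for Lelong
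numbers (\cite[Chapter III]{De}), the mass of $T_k^{n-p}$ on that ball
is then at least $(2\pi)^{n-p}$. Integrating over $Y$, Fatou's lemma
gives
\[
\liminf_k\int g'\,T_k^{n-p}\wedge\Omega^p\geq\int_Yg'\,\Omega^p
\]
for continuous $g'\geq0$ supported near $y$. A partition of unity and
Fatou's lemma on $\Lambda$ give \eqref{finite}.

Finally, take a compactly supported smooth $\xi:\R\to[0,1]$ with
$\xi(0)=1$. Apply Stokes' formula to the closed current $[Y]$ and the
form $\xi(\tau/j)\,\alpha\wedge\Omega^{p-1}$. By \eqref{bounded},
\[
\int_\cM\xi(\tau/j)\,[Y]\wedge\Omega^p\leq
\frac Cj\int_\cM[Y]\wedge\Omega^p .
\]
Letting $j\to\infty$ shows that $Y$ is empty in almost every leaf.
\end{pf}

\subsection{The product inequality}\label{product}

Discard the null set of leaves on which $Z$ is not discrete. As $\mu$
has no atoms, $\mu(Z)=0$.

For $x\in S\setminus Z$, choose holomorphic coordinates $z$ centred at
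$x$, whose closed unit ball lies in $S'$. We obtain them by translating
and rescaling a finite atlas of $M$, so that $dd^c|z|^2$ is uniformly
comparable with $\omega$. Put $e=F(x)/|F(x)|$ and
\[
\Phi=\Big(z,\ \frac F{\langle F,e\rangle}-e\Big),\qquad
D_x(r)=\{|\Phi|<r\}\quad(r\leq1).
\]
Here $\Phi$ is a holomorphic map from
$\{|z|<1,\ \langle F,e\rangle\neq0\}$ to a Hilbert space. If $d_F(x,y)$
denotes the angle between the lines $[F(x)]$ and $[F(y)]$, then
\begin{equation}\label{angle}
|\Phi(y)|^2=|z(y)|^2+\tan^2d_F(x,y).
\end{equation}
By \eqref{T}, $dd^c|\Phi|^2\leq CT$ on $D_x(1)$. For $r<1$, the union of
$\{|\Phi|\leq r\}$ and the finite set $Z\cap\{|z|\leq1\}$ is compact.
Define
\[
m(x)=\mu\big(D_x(\tfrac14)\big),\qquad
I_1(x)=\int_{D_x(1)}T\wedge G,\qquad
I_2(x)=\int_{D_x(1)}T^{n-1}\wedge\omega ,
\]
all measured in the leaf of $x$.

We use Lelong's inequality in the following form. Let $\Psi$ be a
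holomorphic map from a $p$-dimensional complex manifold to a Hilbert
space. Suppose that $\Psi$ vanishes at exactly one point and that
$\{|\Psi|\leq r\}$ is compact. Then
\begin{equation}\label{lelong}
\int_{\{|\Psi|<r\}}(dd^c|\Psi|^2)^p\geq(2\pi r^2)^p .
\end{equation}
This follows from the monotonicity and comparison theorems for Lelong
numbers with weight $\log|\Psi|$ (\cite[Chapter III]{De}).

\begin{lemma}\label{local}
We have $m(x)\leq C\,I_1(x)I_2(x)$.
\end{lemma}

\begin{pf}
Let $W_i=z_i(D_x(\frac12))$, an open subset of $\C$. Let $w\in W_i$ be
different from the finitely many values of $z_i$ on
$Z\cap\{|z|\leq1\}$. Choose $y\in D_x(\frac12)$ with $z_i(y)=w$. Apply
\eqref{lelong} to $\Phi-\Phi(y)$ on the hypersurface $\{z_i=w\}$, with
$r=\frac14$. This gives
\[
\int_{\{z_i=w\}\cap D_x(1)}T^{n-1}\geq1/C .
\]
Integrating over $w$, we obtain
$\operatorname{area}(W_i)\leq CI_2(x)$.

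As in \cite{AB}, consider the Cauchy transform
\[
h_i(w)=\frac1\pi\int_{W_i}\frac{d\operatorname{area}(w')}{w-w'} .
\]
Comparison with a disc of the same area gives
$|h_i|^2\leq\frac4\pi\operatorname{area}(W_i)$. On $W_i$ the function
$h_i-\bar w$ is holomorphic, so $dd^c|h_i|^2\geq dd^c|w|^2$. Therefore
$u=\sum_i|h_i(z_i)|^2$ satisfies
\[
0\leq u\leq CI_2(x),\qquad dd^cu\geq\omega/C
\qquad\text{on }D_x(\tfrac12).
\]
Apply Lemma \ref{cln} on $D_x(\frac12)$, with $h=|\Phi|^2$,
$r_1=\frac1{16}$ and $r_2=\frac14$.
\end{pf}

\begin{lemma}\label{inverse}
We have $\int_\cM m^{-1}d\mu\leq CN$.
\end{lemma}

\begin{pf}
Write $Q(x,r)$ for the balls of the distance
$\operatorname{dist}_\omega+d_F$ on the complement of $Z$ in a leaf. By
\eqref{angle}, there are fixed $r,r'>0$ with
\[
D_x(r')\subset Q(x,r)\subset Q(x,2r)\subset D_x(\tfrac14).
\]
The ideal generated by the $f_j$ is coherent. Choose a smooth
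modification of the chart which makes this ideal invertible and is an
isomorphism outside $Z$. There $[F]$ extends holomorphically, and
$\{|\Phi|\leq r'\}$ is compact. So \eqref{lelong} gives
$\int_{Q(x,r)}T^n\geq1/C$.

If $y\in Q(x,r)$, then $m(x)\geq\mu(Q(y,r))$. By Fubini's formula,
\[
\int_\cM\frac{d\mu}m\leq
C\int_{S'}T^n(y)\int_{Q(y,r)}\frac{d\mu(x)}{m(x)}
\leq C\int_{S'}T^n .
\]
Now use Lemma \ref{mass}.
\end{pf}

\begin{pf}[Proof of Proposition \ref{weight}]
If $y\in D_x(1)$, then $\cos^2d_F(x,y)\geq\frac12$. So \eqref{balanced},
with $e=F(y)/|F(y)|$, gives $\mu\{x:\ y\in D_x(1)\}\leq2/N$. By
Fubini's formula and Lemma \ref{mass},
\[
\int_\cM I_1\,d\mu\leq CN^{3(1-t)-1},\qquad
\int_\cM I_2\,d\mu\leq CN^{-\delta/n}.
\]
Lemmas \ref{local} and \ref{inverse} and H\"older's inequality now give
\begin{align*}
1=\Big(\int_\cM d\mu\Big)^3
&\leq C\Big(\int_\cM(I_1I_2/m)^{1/3}d\mu\Big)^3\\
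&\leq C\int_\cM I_1\,d\mu\int_\cM I_2\,d\mu\int_\cM\frac{d\mu}m
\ \leq\ CN^{3(1-t)-\delta/n}.
\end{align*}
For large $N$ this contradicts \eqref{exponent}.
\end{pf}

\subsection{The proof of the main theorem}\label{endproof}

\begin{pf}[Proof of Theorem \ref{main}]
Suppose that $n\geq3$ or $b=1$, and let $\phi$ be given by Proposition
\ref{weight}. Since $0<t<1$, the function $\phi^{1/t}$ is strictly
plurisubharmonic. It is positive and automorphic.

It remains to treat $n=2$, $b>1$, where the statement follows from
known results. The surface $M$ is non-K\"ahler by Vaisman's theorem
(see \cite{OV7}). So $b_1(M)$ is odd, and $b_1(M)\geq3$. A rational
curve in $M$ would lift to $\tilde M$, where the K\"ahler form is exact.
Hence $M$ is minimal. By Kodaira's classification (\cite{BHPV}), it is a
primary Kodaira surface or a properly elliptic surface.

Belgun \cite{Be} proved that such surfaces carry Vaisman metrics, that
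is, LCK metrics with parallel Lee form. By a theorem of Tsukada
(\cite{Ts}, see also \cite{OV6}), the Lee class of any LCK metric on a
compact Vaisman manifold is the Lee class of a Vaisman metric. Finally,
a Vaisman metric has a positive automorphic potential (see \cite{OV7}).
\end{pf}

\section{Smooth conformal flows and automorphic potential}

We can now remove holomorphicity from the characterization given in
\cite{OV4}.

\begin{theorem}\label{equivalence}
Let $M$ be a compact connected complex manifold of dimension at least
two, and let $[\theta]\in H^1(M,\R)$ be non-zero. The following are
equivalent.
\begin{description}
\item[(i)] $M$ has an LCK metric with Lee class $[\theta]$ and positive
automorphic potential.
\item[(ii)] $M$ has an exact LCK form with Lee class $[\theta]$.
\item[(iii)] $M$ has an LCK form $\omega$ with Lee class $[\theta]$, and
a smooth flow which preserves the conformal class of the 2-form
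$\omega$ and whose lift to $\tilde M$ does not preserve $\Omega$.
\end{description}
\end{theorem}

\begin{pf}
For (i) $\Rightarrow$ (ii), take $\alpha=d^c\phi$. The converse is
Theorem \ref{main}.

If $\omega=d_\theta\eta$, define a vector field $X$ on $M$ by
$i_X\omega=\eta$. Its lift satisfies
$\operatorname{Lie}_X\Omega=d\alpha=\Omega$, which gives (iii).

Assume (iii), and let $X$ generate the flow. On $\tilde M$ we have
$\operatorname{Lie}_X\Omega=f\Omega$ with $f\not\equiv0$. Then
$df\wedge\Omega=0$, so $f$ is constant. Thus $\Omega$ is the
differential of the automorphic form $f^{-1}i_X\Omega$.
\end{pf}

The circle action in the criterion of \cite{OV3} need not be
holomorphic either.

\begin{corollary}\label{circle}
Let $(M,\omega,\theta)$ be a compact LCK manifold with
$H^2_\theta(M)=0$. Then $\tilde M$ has a positive automorphic
potential. This applies whenever $M$ has a smooth $S^1$-action such
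that $\theta$ has non-zero integral along the orbits.
\end{corollary}

\begin{pf}
The first claim is immediate from Theorem \ref{main}. For the second,
lift the action to a flow $\rho_s$ on $\tilde M$, with generator $X$.
The flow commutes with $\Gamma$, and $\rho_1=\gamma\in\Gamma$ with
$\chi(\gamma)\neq1$. Every closed automorphic form $v$ satisfies
\[
(\chi(\gamma)-1)\,v=d\int_0^1\rho_s^*(i_Xv)\,ds .
\]
The integral is automorphic, so $H^*_\theta(M)=0$.
\end{pf}

\begin{corollary}\label{homotopy}
Let $M$ be a compact LCK manifold which is homotopy equivalent to a
compact Vaisman manifold $M'$ with $b_1(M')=1$, for instance to
$S^1\times S^{2n-1}$. Then $M$ has an LCK metric with potential. If
$n\geq3$, it embeds holomorphically in a linear Hopf manifold.
\end{corollary}

\begin{pf}
The Lee field of $M'$ is Killing, so the closure of its flow is a
torus. This torus contains a circle whose orbits are non-zero in
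$H_1(M',\R)=\R$. By the preceding proof, the Morse--Novikov cohomology
of $M'$ vanishes for every non-zero class in $H^1(M',\R)$. It is the
cohomology of a local system, hence a homotopy invariant. So
$H^2_\theta(M)=0$, and Corollary \ref{circle} applies. The embedding is
provided by \cite{OV1} and \cite{OV2}.
\end{pf}

\end{document}
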